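\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sX}{\mathsf{X}}
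\newcommand{\bM}{\mathbf{M}}
\newcommand{\Fl}{\mathscr{F}\ell}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cInd}{\mathrm{c}\text{-}\mathrm{Ind}}

\title[The generic part of integral cohomology]{On the generic part of the integral cohomology of Shimura varieties of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Torsion vanishing theorems use Hecke operators at a prime $p$ to control the $\ell$-torsion cohomology of Shimura varieties for $\ell\neq p$. We extend the theorem of Yang--Zhu to $\ell=p$, up to torsion of bounded exponent. For a Shimura datum of abelian type and an unramified prime $p$, we show that the spherical Hecke operator $p^cL(1,\Ad)^{-1}$ annihilates the cohomology below the middle degree with coefficients in any abelian group. The integer $c$ depends neither on the coefficients nor on the level away from $p$. The proof takes place on the generic fiber and is based on geometric Sen theory.
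\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main results}
We study the action of the Hecke algebra at a prime $p$ on the cohomology of a Shimura variety outside the middle degree. Our main concern is the case of $p$-torsion coefficients, which the existing torsion vanishing theorems exclude.

Let $(\sG,\sX)$ be a Shimura datum and $d=\dim_\CC\sX$. For a neat level $K$, let $\Sh_K=\sG(\QQ)\backslash\sX\times\sG(\AAA_f)/K$. We use singular cohomology. Let $p$ be a prime such that $G=\sG_{\QQ_p}$ is unramified. Fix a reductive model of $G$ over $\ZZ_p$ with a Borel pair $(B,T)$, and put
$$K_p^{\mathrm{hs}}=G(\ZZ_p),\qquad H=\ZZ[K_p^{\mathrm{hs}}\backslash G(\QQ_p)/K_p^{\mathrm{hs}}].$$
Let $\xi$ be a homomorphism from $H$ to an algebraically closed field of characteristic different from $p$, in which we fix $\sqrt p$. It has a Satake parameter $s_\xi\in\hat T\rtimes\phi\subseteq{}^LG$, where $\phi$ is the Frobenius.

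\begin{defn}
We say that $\xi$ is \emph{generic} if $p$ is not an eigenvalue of $s_\xi$ on $\hat\fg/\hat\ft$.
\end{defn}

By local Tate duality this agrees with \cite[Definition 1.1]{YZ}. The following conjecture is due to Hamann--Lee \cite{HL}.

\begin{conj}\label{conj}
Let $\ell\neq p$ and let $\Lambda=\overline\FF_\ell$ or $\overline\QQ_\ell$. If $\xi\colon H\to\Lambda$ is generic, then $H^i(\Sh_{K^pK_p^{\mathrm{hs}}},\Lambda)_\xi=0$ for $i<d$ and $H^i_c(\Sh_{K^pK_p^{\mathrm{hs}}},\Lambda)_\xi=0$ for $i>d$.
\end{conj}

The works closest to ours are the following.
\begin{enumerate}
\item Special cases and weaker forms of the conjecture were obtained by Boyer \cite{Boyer}, Caraiani--Scholze \cite{CS17,CS24}, Koshikawa \cite{Kos}, Hamann--Lee \cite{HL} and Daniels--van Hoften--Kim--Zhang \cite{DHKZ}.
\item Yang--Zhu \cite{YZ} proved the conjecture for data of abelian type when $p>2$ and, if $\Lambda=\overline\FF_\ell$, the prime $\ell$ exceeds the Coxeter number of every simple factor of $\sG_\ad$.
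\item Caraiani--Hamann--Zhang \cite{CHZ} proved an analogue for intersection cohomology in certain cases.
\item A'Campo--Hevesi--Thorne--Whitmore \cite[\S2]{AHTW} proved a quantitative version for quasi-split unitary similitude groups, with $p$ completely split in the CM field. They show that an explicit operator $M^a\Delta^b$ kills the cohomology below the middle degree with $\ell$-power torsion coefficients. Here $M$ is an integer, $\Delta$ is the equation of the non-generic locus, and $b$ is the number of Newton strata.
\end{enumerate}
All of these results require $\ell\neq p$. The vanishing theorems we know for $p$-torsion coefficients that impose conditions only at $p$ are of a different kind. They assume that the weight is sufficiently regular \cite{LS} or that the level at $p$ is infinite \cite{Sch15,CGH}.

We define $\cD\in H[1/p]$ by its Satake transform
\begin{equation}\label{eq-D}
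\xi(\cD)=\det(1-p^{-1}s_\xi\mid\hat\fg)=\frac{|T(\FF_p)|}{p^{\dim T}}\,\det(1-p^{-1}s_\xi\mid\hat\fg/\hat\ft).
\end{equation}
This is the inverse of the adjoint $L$-factor at $1$. Our main theorem makes no assumption on the coefficients.

\begin{thm}\label{thm-main}
Let $(\sG,\sX)$ be of abelian type and let $p$ be an unramified prime, possibly $p=2$. There is an integer $c$, with $p^c\cD\in H$, such that for every neat $K^p\subseteq\sG(\AAA_f^p)$ and every abelian group $\Lambda$,
\begin{align*}
p^c\cD\cdot H^i(\Sh_{K^pK_p^{\mathrm{hs}}},\Lambda)&=0\quad\text{for }i<d,\\
p^c\cD\cdot H^i_c(\Sh_{K^pK_p^{\mathrm{hs}}},\Lambda)&=0\quad\text{for }i>d.
\end{align*}
\end{thm}

The essential case is $\Lambda=\ZZ/p^n$, where the content of the theorem is that $c$ is independent of both $n$ and $K^p$. Part (1) of the next statement is the case $\ell=p$ of Conjecture \ref{conj}, up to bounded torsion.

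\begin{cor}\label{cor-main}
Keep the assumptions of Theorem \ref{thm-main}.
\begin{enumerate}
\item Let $\xi\colon H\to\overline\ZZ_p$ be generic over $\overline\QQ_p$. For $i<d$, the $\xi$-eigenspace of $H^i(\Sh_{K^pK_p^{\mathrm{hs}}},\overline\ZZ_p/p^n)$ is killed by the nonzero number $\xi(p^c\cD)$, for all $n$ and $K^p$. Moreover,
$$\Big(\big(\varprojlim_n\varinjlim_{K^p}H^i(\Sh_{K^pK_p^{\mathrm{hs}}},\ZZ/p^n)\big)\otimes_{\ZZ_p}\overline\QQ_p\Big)_\xi=0.$$
\item If the Shimura varieties are proper, then $p^c\cD$ kills the whole torsion subgroup of $H^*(\Sh_{K^pK_p^{\mathrm{hs}}},\ZZ)$, for every $K^p$.
\item Conjecture \ref{conj} holds for $\overline\QQ_\ell$, and for $\overline\FF_\ell$ whenever $\ell\nmid p|T(\FF_p)|$.
\end{enumerate}
\end{cor}

\begin{eg}
For modular curves, $\cD=p^{-4}(p-1)^2\big((p+1)^2-T_p^2S_p^{-1}\big)$. The eigensystem $\xi_n\colon(T_p,S_p)\mapsto(1+p+p^n,1)$ is generic over $\overline\QQ_p$, yet it occurs on a class of order $p^n$ in $H^0$ with coefficients in $\ZZ/p^n$. So Corollary \ref{cor-main}(1) cannot be replaced by actual vanishing, and its dependence on $\xi$ is sharp up to the constant $c$.
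\end{eg}

There is also a version for arbitrary primes and arbitrary levels at $p$.

\begin{thm}\label{thm-any-level}
Let $(\sG,\sX)$ be of abelian type and let $p$ be a prime such that $G$ is quasi-split. Let $K_p\subseteq G(\QQ_p)$ be open and compact, and let $\pi$ be an irreducible complex representation with a Whittaker model and with $\pi^{K_p}\ne0$. Then some element of $\ZZ[K_p\backslash G(\QQ_p)/K_p]$ is nonzero on $\pi^{K_p}$ and kills $H^i(\Sh_{K^pK_p},\Lambda)$ for all $i<d$, all neat $K^p$ and all abelian groups $\Lambda$.
\end{thm}

\begin{rmk}
We point out what is not proved here. We do not compute $c$. In particular, Theorem \ref{thm-main} gives no information for $\Lambda=\overline\FF_p$. If $\ell$ divides $|T(\FF_p)|$, it only bounds the exponent of the $\ell$-torsion in the generic part, whereas \cite{YZ} gives vanishing when its hypotheses hold. We do not treat data that are not of abelian type.
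\end{rmk}

\subsection{Overview of the proof}
The proofs in \cite{HL,YZ,AHTW} use $\ell$-adic sheaves on spaces of residue characteristic $p$, so they do not apply to $p$-torsion coefficients. We use a different argument, which involves neither Igusa varieties nor a local Langlands correspondence.

A linear form $Y$ on $\fg=\operatorname{Lie}G$ defines characters $\psi_m$ of $p$-power order on small congruence subgroups $G_m$, as in the work of Rodier \cite{Rod} and M\oe glin--Waldspurger \cite{MW}. When $Y$ is regular nilpotent, the Casselman--Shalika formula shows that a $p$-power multiple of $\cD$ factors through the cohomology of the local system $\cL_m$ attached to $\psi_m$. It therefore suffices to prove that this cohomology is killed by a fixed power of $p$ in degrees $i<d$. This is Theorem \ref{thm-types}, and its proof has three steps.
\begin{enumerate}
\item The de Rham realization of $\cL_m$ is a line bundle with connection. We show that its connection form is close to $p^{-2m}Y(\theta)$, where $\theta$ is the geometric Sen operator of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. The form $Y(\theta)$ vanishes only on one fiber of the Hodge--Tate period map.
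\item Away from that fiber, the connection form is much larger than the derivations, so the covariant derivative is invertible. This mechanism is familiar from $p$-adic differential equations. We deduce that the local cohomology of $\cL_m$ with coefficients in a truncation of $\AAA_{\inf}$ is killed by a fixed power of $p$ times $(p-[p^\flat])^2$, uniformly in the tame level.
\item Scholze's fake Hasse invariants \cite{Sch15} give an ample divisor $Z$ which avoids the fiber. By the primitive comparison theorem and step (2), restriction to $Z$ is killed by a fixed power of $p$. By the Lefschetz theorem, it is injective in degrees $i<d$.
\end{enumerate}
The estimate in step (1) also handles coefficients of order prime to $p$.

\subsection{Notations and conventions}
Let $C=\CC_p$, with $|p|=p^{-1}$. We fix an isomorphism $C\simeq\CC$ and use it to trivialize Tate twists. All norms on functions are supremum norms. We put
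$$\eta=p-[p^\flat]\in A_{\inf}=W(\cO_C^\flat),\qquad A_r=A_{\inf}/\eta^r.$$
The ring $A_r$ is $p$-torsion free. Since $[p^\flat]$ divides $p^r$ in $A_r$, an almost zero $A_r$-module is killed by $p^r$. We write $t=\log[\epsilon]$ for Fontaine's element.

We follow \cite{DLLZ1} for log adic spaces. In particular, fiber products of Kummer \'etale maps are normalized. On the pro-Kummer \'etale site we put $\AAA_{r,n}=\AAA_{\inf}/(\eta^r,p^n)$. For a compact subgroup $J$ of a $p$-adic group, $e_J$ denotes its Haar probability measure.

\section{Characters of congruence subgroups}\label{section-hecke}
In this section we introduce the characters $\psi_m$ and relate them to $\cD$. Let $G$ be a connected reductive group over $\QQ_p$, with Lie algebra $\fg=\fg_\der\oplus\fz$.

\subsection{Admissible pairs}
\begin{defn}
An \emph{admissible pair} $(L,Y)$ consists of a lattice $L=L_\der\oplus L_\fz\subseteq\fg$ with $[L,L]\subseteq p^2L$, and a linear form $Y\colon\fg\to\QQ_p$ with $Y(\fz)=0$ and $Y(L)\subseteq\ZZ_p$.
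\end{defn}

For large $m$, the set $G_m=\exp(p^mL)$ is an open pro-$p$ subgroup of $G(\QQ_p)$. The logarithm identifies $G_m/G_{m'}$ with $p^mL/p^{m'}L$ for $m\le m'\le2m$. Let $\zeta=e^{2\pi i/p^m}$ and $R_m=\ZZ[\zeta]$. We define characters of $G_m/G_{2m}$ by
$$\chi_m(g)=p^{-m}Y(\log g)\in\ZZ/p^m,\qquad\psi_m=\zeta^{\chi_m}\colon G_m\to R_m^\times.$$

Assume that $G$ is quasi-split. Let $B=TN$ be a Borel subgroup with opposite $B^-$, and let $\psi_N$ be a generic character of $N(\QQ_p)$. Then $\psi_N(\exp x)=e^{2\pi i\{Y(x)\}}$ for a linear form $Y$ on $\operatorname{Lie}N$, where $\{\cdot\}$ is the fractional part. We extend $Y$ by zero on $\operatorname{Lie}B^-$. Under the Killing form it is a regular nilpotent element. Choose $L$ graded by the cocharacter $2\rho^\vee$ and such that $(L,Y)$ is admissible.

Put $\tau=2\rho^\vee(p)$ and $J_m=\tau^{-m}G_m\tau^m$. Let $\psi_m'$ be the character of $J_m$ conjugate to $\psi_m$, and $e_m$ its idempotent. We have $J_m=N_m\cdot(J_m\cap B^-)$ with $N_m=J_m\cap N$. The groups $N_m$ increase to $N(\QQ_p)$, and the groups $J_m\cap B^-$ shrink to $1$. Since $Y\circ\Ad(\tau^m)=p^{2m}Y$, the character $\psi'_m$ equals $\psi_N$ on $N_m$ and is trivial on $J_m\cap B^-$. Hence, for any open compact subgroup $K$ and all large $m$,
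\begin{equation}\label{eq-idempotent}
e_me_K=e_{N_m,\psi_N}e_K,
\end{equation}
where $e_{N_m,\psi_N}$ is the idempotent of $\psi_N|_{N_m}$.

\subsection{The spherical Hecke algebra}
Now let $G$ be unramified and $K=G(\ZZ_p)$. Take for $\psi_N$ an unramified principal character in the sense of \cite{CaSh}. The following computation is a form of the unramified calculation in \cite[\S2]{LM}.

\begin{prop}\label{prop-CS}
For all large $m$, we have $|G(\FF_p)|\,e_Ke_me_K\in p^\ZZ\cdot\cD$.
\end{prop}
\begin{proof}
Let $\nu$ be a complex unramified character of $T(\QQ_p)$, with Satake parameter $s$. Let $I(\nu)$ be the normalized induction and $v_\nu$ the spherical vector with $v_\nu(1)=1$. Give $N(\ZZ_p)$ volume $1$, and let $w_0\in K$ represent the longest Weyl element. The invariant pairing with $\langle v_\nu,v_{\nu^{-1}}\rangle=1$ is
$$\langle f,f'\rangle=\kappa\int_{N(\QQ_p)}f(w_0n)f'(w_0n)\,dn,\qquad\kappa=\frac{p^{\dim N}}{|(G/B)(\FF_p)|}.$$

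Let $f_\nu\in I(\nu)$ be supported on $B(\QQ_p)w_0N(\ZZ_p)$ and equal to $1$ on $w_0N(\ZZ_p)$. By \cite[\S1 and Theorem 5.4]{CaSh}, the space of $(N,\psi_N)$-coinvariants of $I(\nu)$ is the line spanned by $f_\nu$, and in it
$$v_\nu=W(\nu)f_\nu,\qquad W(\nu)=\det(1-p^{-1}s\mid\hat\fn).$$
So $e_{N_m,\psi_N}v_\nu=W(\nu)e_{N_m,\psi_N}f_\nu$ for large $m$. The function $n\mapsto(e_{N_m,\psi_N}f_\nu)(w_0n)$ is $\vol(N_m)^{-1}\psi_N$ on $N_m$ and zero elsewhere. The same holds for $(\nu^{-1},\psi_N^{-1})$. Using \eqref{eq-idempotent}, we get
$$\langle e_mv_\nu,v_{\nu^{-1}}\rangle=\kappa\,\vol(N_m)^{-1}\,W(\nu)W(\nu^{-1})$$
for all $m\geq m(\nu)$.

For each $m$ both sides are regular functions of $\nu$. A complex torus is not a countable union of proper closed subvarieties, so $m(\nu)$ can be chosen independently of $\nu$. The left side is the Satake transform of $e_Ke_me_K$. Since $|G(\FF_p)|\kappa\in p^\ZZ|T(\FF_p)|$ and $\vol(N_m)\in p^\ZZ$, the result follows from \eqref{eq-D}.
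\end{proof}

\begin{cor}\label{cor-factor}
For all large $m$, some $p$-power multiple of $\cD$, viewed as an endomorphism of $R_m[G(\QQ_p)/K]$, factors through $\cInd_{G_m}^{G(\QQ_p)}R_m(\psi_m)$.
\end{cor}
\begin{proof}
The compact induction is isomorphic to that of $\psi'_m$. Let $K'=K\cap\ker\psi'_m$. Right convolution with $[K:K']e_m$ maps $R_m[G(\QQ_p)/K]$ into the compact induction. Right convolution with $[J_m:K']e_K$ maps it back. The composite is $[K:K'][J_m:K']\,e_Ke_me_K$. Since $J_m$ is pro-$p$, the product of the two indices lies in $p^\ZZ|G(\FF_p)|$.
\end{proof}

\section{Local acyclicity}\label{section-local}
In this section we study the cohomology of the local system attached to $\psi_m$ on the locus where the Sen operator pairs nontrivially with $Y$. We fix an admissible pair $(L,Y)$ and an embedding $G\subseteq\GL_h$, and we extend $Y$ linearly to $h\times h$ matrices.

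\subsection{Towers of log adic spaces}
Let $\overline X$ be a smooth projective variety of dimension $d$ over $\overline\QQ_p$, and let $X$ be the complement of a strict normal crossings divisor. We regard $\overline X$ as a log adic space over $C$. Suppose we are given:
\begin{itemize}
\item a pro-Kummer \'etale $G_{m_0}$-torsor $\overline X_\infty=\varprojlim\overline X_m\to\overline X=\overline X_{m_0}$, where $\overline X_m=\overline X_\infty/G_m$;
\item a finite Kummer \'etale cover $\overline X(N)\to\overline X$ for every positive integer $N$ prime to $p$.
\end{itemize}
We write $\cL_m$ for the $R_m$-local system on $\overline X_m$ defined by $\psi_m$, and also for its pullbacks.

A \emph{chart} is an affinoid open $U_0\subseteq\overline X$ with a map $(T_1,\dots,T_d)$ to the unit polydisc, defined over a finite extension of $\QQ_p$. We require this map to be a composite of rational embeddings and finite \'etale maps, and the boundary to be $T_1\cdots T_d=0$. Adjoining all roots of the $T_i$ gives a log affinoid perfectoid cover $\widetilde U_0\to U_0$ with group $\Gamma=\widehat\ZZ^d$; see \cite[\S6.1]{DLLZ1}. For $\gamma\in\Gamma$, let $\gamma_i\in\ZZ_p$ be the $p$-component of its $i$-th coordinate.

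\begin{assump}\label{assump}
The space $\overline X$ is covered by finitely many charts $U_0$ with the following properties.
\begin{enumerate}
\item There are commuting nilpotent matrices $\Theta_1,\dots,\Theta_d$ over $\cO(U_0)$ and an invertible matrix $P$ over $\widehat\cO(\widetilde U_0\times_{\overline X}\overline X_\infty)$ such that
$$(\gamma,g)\cdot P=\exp\Big(-\sum_i\gamma_i\Theta_i\Big)Pg\qquad\text{for }(\gamma,g)\in\Gamma\times G_{m_0}.$$
\item There are finitely many functions $S_j\in\cO(U_0)$, each a unit times a monomial in the $T_i$, with the following property. For every $N$, after adjoining the $S_j^{1/N}$, the cover $\overline X(N)$ comes from a finite \'etale algebra over the ring of power-bounded functions.
\end{enumerate}
\end{assump}

We fix such charts and put $\theta_i=P^{-1}\Theta_iP$. These matrices are $\Gamma$-invariant. They are the components of the geometric Sen operator.

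\begin{defn}
Let $m_1\ge m_0$. An affinoid $U$, Kummer \'etale over $\overline X_{m_1}$, is \emph{good} if the following two conditions hold.
\begin{enumerate}
\item It is obtained from one of the charts by rational embeddings and finite Kummer \'etale maps.
\item There are an index $i$ and a unit $u\in\cO(U)$ with $|Y(\theta_i)/u-1|\le p^{-1}$ on $U\times_{\overline X_{m_1}}\overline X_\infty$.
\end{enumerate}
\end{defn}

For any space $U$ over $\overline X_{m_1}$, we put
$$U_{m,N}=U\times_{\overline X_{m_1}}\overline X_m\times_{\overline X}\overline X(N).$$
When $U$ lies over a chart, let $U'_{m,N}$ be obtained from $U_{m,N}$ by adjoining the $S_j^{1/N}$. It is a torsor over $U_{m,N}$ under a group of order prime to $p$.

For the rest of this section we fix a good $U$, together with $i$ and $u$. We put $\partial=T_i\,\partial/\partial T_i$. The symbol $O(1)$ denotes a quantity bounded in terms of these fixed data. In particular, the bound is independent of $m$ and $N$.

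\subsection{An estimate on discs}
Let $D(r)$ be the disc $|z-1|\le r$. The derivation $\partial$ is bounded on $\cO(U)$. So, for some $0<r_0<1$, the series $\exp(\log z\cdot\partial)$ defines an action of $D(r_0)$ on $U$. It multiplies $T_i$ by $z$ and fixes the other coordinates.

\begin{prop}\label{prop-disc}
Let $m$ be large and $\rho=\lceil5m/4\rceil$. Let $C'/C$ be a complete algebraically closed extension, and let $x\in U'_{m,N}(C')$ lie outside the boundary.
\begin{enumerate}
\item The orbit map of the image of $x$ in $U$ lifts to a map $D=D(p^{-\rho})_{C'}\to U'_{m,N}$ sending $1$ to $x$.
\item The $\ZZ/p^m$-torsor defined by $\chi_m$ pulls back to $y^{p^m}=F$, where $F$ is a unit on $D$ with $F(1)=1$ and
$$|p^mF'(1)/u(x)-1|\le p^{-1}.$$
\end{enumerate}
How large $m$ must be does not depend on $N$, $C'$ or $x$.
\end{prop}
\begin{proof}
(1) A $\ZZ/p^k$-torsor on $D(r)_{C'}$ is obtained by extracting a $p^k$-th root of a unit $F$ with $F(1)=1$. Such a unit satisfies $|F-1|\le|z-1|/r$. So the torsor splits on $D(rp^{-k-2})$.

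Apply this successively to the abelian quotients $G_j/G_{\min(2j,m)}$, for $j=m_1,2m_1,4m_1,\dots$. It follows that $\overline X_m\to\overline X_{m_1}$ splits on the disc of radius $r_0p^{-m-2\lceil\log_2m\rceil}$. This disc contains $D$ when $m$ is large.

Units on a disc have $N$-th roots, and a finite \'etale cover of the formal affine line splits on every smaller disc. So the remaining covers split on $D$ by Assumption \ref{assump}(2).

(2) Put $w=1+(z-1)/p^\rho$, and let $\TT\subseteq D$ be the torus $|w|=1$. It contains the point $z=1$. We use two standard facts, which hold up to multiplication by an absolute power of $p$; see \cite[Lemmas 5.5 and 5.6]{Sch13} and \cite[Lemma 3.24]{Survey}.
\begin{itemize}
\item The group $H^0(\TT,\widehat\cO^+/p^k)$ is $\cO^+(\TT)/p^k$.
\item The module $H^1(\TT,\widehat\cO^+/p^k)$ is $(\cO^+(\TT)/p^k)\,dw$, and the Kummer class of a unit is its logarithmic differential.
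\end{itemize}

Lift $x$ to a point $\tilde x$ at infinite level, with all roots of the coordinates adjoined. This gives a homomorphism $\sigma\mapsto(\gamma(\sigma),g(\sigma))$ from $\pi_1(\TT)$ to $\Gamma\times G_m$. We have $\gamma_j(\sigma)=0$ for $j\ne i$. The character $\gamma_i$ is the Kummer character of $z$, which is divisible by $p^m$ because $\rho\ge m+2$.

The matrices $P^{\pm1}$ and $\Theta_i$ are bounded. Assumption \ref{assump}(1) therefore gives
\begin{equation}\label{eq-cocycle}
P^{-1}\sigma(P)=\exp(-\gamma_i(\sigma)\theta_i)\,g(\sigma)\equiv1+\log g(\sigma)-\gamma_i(\sigma)\theta_i\pmod{p^{2m-O(1)}}.
\end{equation}
In particular, $P$ is invariant modulo $p^{m-O(1)}$. By the first fact, $P=P_1(1+Q)$ with $P_1\in\GL_h(\cO(\TT))$ and $Q\equiv0\pmod{p^{m-O(1)}}$. Then $P^{-1}\sigma(P)\equiv1+\sigma Q-Q$ modulo $p^{2m-O(1)}$. Also, the function
$$v=Y(P_1^{-1}\Theta_iP_1)\in\cO(\TT)$$
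is congruent to $Y(\theta_i)$ modulo $p^{m-O(1)}$. Subtracting $1$ from \eqref{eq-cocycle} and applying $p^{-m}Y$, we obtain
$$\chi_m(g(\sigma))-v\cdot p^{-m}\gamma_i(\sigma)\equiv(\sigma-1)\big(p^{-m}Y(Q)\big)\pmod{p^{m-O(1)}}.$$

Here $\|p^{-m}Y(Q)\|\le p^{O(1)}$. The two characters on the left are the Kummer classes of $F$ and of $z^{1/p^m}$. By the second fact,
$$d\log F-p^{-m}v\,d\log z\in p^{m-O(1)}\cO^+(\TT)\,dw.$$
Now evaluate at $z=1$, using $dw=p^{-\rho}dz$. This gives
$$|p^mF'(1)-Y(\theta_i)(\tilde x)|\le p^{\rho-2m+O(1)}.$$
The right side tends to $0$ as $m\to\infty$, while $|u|$ is bounded below. This proves (2).
\end{proof}

\subsection{Coefficients of $p$-power order}
Put $\varepsilon_m=\sum_{g\in G_m/G_{2m}}\psi_m(g)^{-1}g$. We first deduce from Proposition \ref{prop-disc} that $\partial$ is invertible on isotypic functions.

\begin{lemma}\label{lemma-derivation}
Let $m$ be large. Let $f$ be a function on a finite cover of $U'_{2m,N}$ obtained by adjoining roots of the $T_j$ for $j\ne i$, and roots of $T_i$ of order prime to $p$. Assume that $G_m$ acts on $f$ by $\psi_m^a$, where $a$ is an integer prime to $p$. Then
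$$\|a^{-1}p^{2m}u^{-1}\partial f-f\|\le p^{-1}\|f\|.$$
\end{lemma}
\begin{proof}
The norm can be computed at $C$-points outside the boundary. Take the disc $D$ of Proposition \ref{prop-disc} through the image of such a point $x$. The additional roots exist on $D$. So the pullback of $f$ has the form $y^af_1$, where $y^{p^m}=F$, $f_1\in\cO(D)$ and $\|f_1\|\le\|f\|$.

On $D$ the derivation $\partial$ is $z\,d/dz$. Cauchy's inequality gives
$$|\partial f(x)-ap^{-m}F'(1)f(x)|=|f_1'(1)|\le p^\rho\|f\|.$$
Multiply by $a^{-1}p^{2m}u(x)^{-1}$ and use Proposition \ref{prop-disc}(2). The error is at most $p^{\rho-2m+O(1)}\|f\|$, which is at most $p^{-1}\|f\|$ for large $m$.
\end{proof}

Fix such an $m$. Let $(\widetilde B_N,\widetilde B_N^+)$ be the perfectoid algebra of $U'_{2m,N}\times_{U_0}\widetilde U_0$. Let $\gamma\in\Gamma$ be the element $1$ of the factor $\ZZ_p$ in the $i$-th coordinate.

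\begin{lemma}\label{lemma-Tate}
We have $\widetilde B_N=\widetilde B_N^\gamma\oplus(\gamma-1)\widetilde B_N$, and $\gamma-1$ is bijective on the second summand. The norms of its inverse and of the projection $\mathrm{pr}$ to $\widetilde B_N^\gamma$ are bounded independently of $N$. The functions on the finite covers in Lemma \ref{lemma-derivation} are dense in $\widetilde B_N^\gamma$.
\end{lemma}
\begin{proof}
First omit the cover $\overline X(N)$ and the roots of the $S_j$, and call the resulting perfectoid algebra $\widetilde B$. For suitable $k$, the space $U\times_{\overline X_{m_1}}\overline X_{2m}$ becomes \'etale over the polydisc after adjoining the $T_j^{1/k}$ to both. Let $B_k$ be its algebra after this base change.

As in \cite[Lemma 4.5]{Sch13} and \cite[\S6.1]{DLLZ1}, the Banach space $\widetilde B$ is the completed direct sum of the spaces $B_kT^b$, for $b\in(\QQ\cap[0,1/k))^d$. The element $\gamma$ has finite order on $B_k$. So $\widetilde B$ is a completed direct sum of eigenspaces of $\gamma$. The eigenvalues are $p$-power roots of unity, and each of them other than $1$ is at distance at least $p^{-1}$ from $1$. This proves the statements for $\widetilde B$.

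Now let $E_N$ be obtained from $\cO(U_0)$ by adjoining the $T_j^{1/N}$. Then $\widetilde B_N=\widetilde B\otimes_{E_N}E_N'$, where $E'_N$ is a finite \'etale $E_N$-algebra on which $\gamma$ acts trivially. By Assumption \ref{assump}(2), $E'_N$ is built in two stages.
\begin{itemize}
\item One adjoins $N$-th roots of finitely many fixed units $s$. Each such step has the dual bases $(s^{j/N})$ and $(N^{-1}s^{-j/N})$, $0\le j<N$, for the trace form.
\item One takes an extension which is finite \'etale on power-bounded elements.
\end{itemize}
Hence there are elements $x_j,y_j\in E'_N$, of norm bounded independently of $N$, such that $f=\sum_jx_j\operatorname{tr}(y_jf)$ for all $f\in\widetilde B_N$.

A bounded $E_N$-linear operator $\Phi$ on $\widetilde B$ extends to $\widetilde B_N$ by the formula $f\mapsto\sum_jx_j\Phi(\operatorname{tr}(y_jf))$. The trace has norm at most $1$, so the extension has norm at most a fixed multiple of $\|\Phi\|$. Apply this to $\mathrm{pr}$ and to $(\gamma-1)^{-1}(1-\mathrm{pr})$. The density statement also passes to the tensor product.
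\end{proof}

\begin{prop}\label{prop-local-p}
Let $m$ be large and $r\ge2$. There is an integer $c$ such that $p^c\eta^2\varepsilon_m$ annihilates $H^j(U_{2m,N},\AAA_{r,n})\otimes_\ZZ R_m$ for all $j\le d$, all $N$ and all $n$.
\end{prop}
\begin{proof}
The group in question is a direct summand of the analogous group for $U'_{2m,N}$. By almost vanishing on log affinoid perfectoid objects \cite[\S5.4]{DLLZ1}, the latter is almost isomorphic to $H^j(\Gamma,M_{r,n,N})$, where
$$M_{r,n,N}=\big(A_{\inf}(\widetilde B_N^+)/(\eta^r,p^n)\big)\otimes_\ZZ R_m.$$
By the Hochschild--Serre spectral sequence for $\gamma^{\ZZ_p}\subseteq\Gamma$, it suffices to find $c$ such that $p^c\eta\varepsilon_m$ kills the kernel and the cokernel of $\gamma-1$ on every $M_{r,n,N}$.

To keep track of uniformity, put
$$\bM_r=\varepsilon_m\cdot\Big(\prod_{n,N}M_{r,n,N}\Big)[1/p].$$
Products and localization are exact, and $\varepsilon_m$ is a $p$-power multiple of an idempotent. So we must show that $\eta$ kills the kernel and the cokernel of $\gamma-1$ on $\bM_r$.

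The $\eta$-adic filtration of $\bM_r$ has $r$ graded pieces, each isomorphic to $\bM_1$. The extension $0\to\bM_1\to\bM_2\to\bM_1\to0$ defines a Bockstein map
$$\beta\colon\ker(\gamma-1\mid\bM_1)\to\operatorname{coker}(\gamma-1\mid\bM_1).$$
We claim that $\beta$ is bijective. By the uniform bounds in Lemma \ref{lemma-Tate}, its source and its target are both identified with $\mathrm{pr}(\bM_1)$.

To compute $\beta$, consider a finite layer of $\widetilde B_N$ which is \'etale over the polydisc with coordinates $T_j^{1/k}$. It has a model over a finite extension of $\QQ_p$, and $\overline\QQ_p\subseteq B^+_{\mathrm{dR}}$. By \'etaleness, the functions on the model have a unique continuous lift $f\mapsto\tilde f$ to $A_{\inf}(\widetilde B_N^+)[1/p]/\eta^2$ which is an algebra homomorphism and sends each $T_j^{1/k}$ to its Teichm\"uller lift. We have
$$\gamma\tilde f=\widetilde{\gamma f}+t\,\partial(\gamma f),$$
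because both sides are algebra homomorphisms which lift $\gamma$ and agree on the coordinates. If $\gamma f=f$, then $(\gamma-1)\tilde f=t\,\partial f$. Another choice of lift changes this by an element of $\eta(\gamma-1)\widetilde B_N$.

By linearity and density, $\beta$ is induced by $(t/\eta)\partial$ on $\widetilde B_N^\gamma$, where $t/\eta$ is viewed in $C^\times$. The space $\varepsilon_m(\widetilde B_N^\gamma\otimes_\ZZ R_m)$ is the sum of the $\psi_m^a$-eigenspaces of $\widetilde B_N^\gamma$, for $a\in(\ZZ/p^m)^\times$. By Lemma \ref{lemma-derivation} and the geometric series, $\partial$ is invertible on it, and the norms of $\partial^{\pm1}$ are bounded independently of $N$. This proves the claim.

Suppose that $(\gamma-1)\eta^jx=0$ in $\bM_r$, with $j\le r-2$. Then the image of $x$ in $\bM_1$ lies in $\ker\beta=0$. By induction on $j$, the kernel of $\gamma-1$ is contained in $\eta^{r-1}\bM_r$. The surjectivity of $\beta$ gives $\eta\bM_r\subseteq(\gamma-1)\bM_r+\eta^2\bM_r$. Iterating, we get $\eta\bM_r\subseteq(\gamma-1)\bM_r$.
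\end{proof}

\subsection{Coefficients of order prime to $p$}
\begin{prop}\label{prop-local-l}
Let $m$ be large, let $\ell\ne p$, and let $W$ be the complement of the boundary in $U_{m,N}$. Then $R\Gamma(W,\cL_m/\ell^n)=0$ for all $N$ and $n$.
\end{prop}
\begin{proof}
Proposition \ref{prop-disc}(1) and Cauchy's inequality give $\|\partial\|\le p^\rho$ on $\cO(U_{m,N})$. So the action of $D(p^{-\rho-2})$ lifts to $W$. Let
$$\mathcal W=\{(x,z)\in W\times D(p^{-\rho-2}) : |u(x)(z-1)|\le p^{-2m-1/(p-1)}\}.$$
For large $m$, the projection $q_1\colon\mathcal W\to W$ is a trivial bundle of closed discs. The function $|u|$ is constant along orbits, so $(x,z)\mapsto(zx,z^{-1})$ is an involution of $\mathcal W$. Thus the action map $q_2\colon\mathcal W\to W$ is also such a bundle, and
$$R\Gamma(W,\cL_m/\ell^n)=R\Gamma(W,Rq_{1*}q_2^*\cL_m/\ell^n).$$
The direct image is overconvergent, and its stalks are the cohomology of the geometric fibers \cite[\S\S2.6, 8.2]{Huber}. It therefore suffices to treat the fiber over a point $x\in W(C')$.

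Let $F$ be as in Proposition \ref{prop-disc} and $b=F'(1)$. The fiber is the disc $|b(z-1)|\le p^{-m-1/(p-1)}$, of radius $p^{-2m+O(1)}$. On it,
$$|F-1-b(z-1)|\le p^{2\rho-4m+O(1)}\le p^{-m-2}.$$
So $F$ and $1+b(z-1)$ differ by a $p^m$-th power. The $\mu_{p^m}$-torsor is therefore
$$\{y:|y^{p^m}-1|\le p^{-m-1/(p-1)}\}.$$
This is a disjoint union of closed discs of radius $p^{-1/(p-1)}$, each stable under $\mu_p$. Hence $\mu_p$ acts trivially on its cohomology, and no faithful character of $\mu_{p^m}$ occurs there.
\end{proof}

\section{Generic part of the integral cohomology of Shimura varieties}\label{section-shimura}
Let $(\sG,\sX)$ be of abelian type, and let $p$ be any prime. Let $\Fl$ be the flag variety over $C$ which is the target of the Hodge--Tate period map. For $x\in\Fl$, let $\fn_x\subseteq\fg_C$ be the nilpotent radical of its stabilizer. For an admissible pair $(L,Y)$, put
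$$\Fl^Y=\{x\in\Fl:Y(\fn_x)=0\},\qquad\delta=\dim\Fl^Y.$$
Under the Killing form, $\Fl^Y$ is the variety of parabolic subalgebras of the given type which contain $Y$. If $Y$ is regular nilpotent, it is a single point and $\delta=0$.

\begin{thm}\label{thm-types}
For every large $m$ there is an integer $c$ with the following property. For all neat $K^p$ and all abelian groups $\Lambda$, the integer $p^c$ kills $H^i(\Sh_{K^pG_m},\cL_m\otimes\Lambda)$ for $i<d-\delta$, and kills $H^i_c(\Sh_{K^pG_m},\cL_m\otimes\Lambda)$ for $i>d+\delta$.
\end{thm}

The complexes $R\Gamma(\Sh_{K^pG_m},\cL_m)$ are perfect over $\ZZ$. By the universal coefficient theorem and Poincar\'e duality, applied to $Y$ and $-Y$, it suffices to treat $H^i$ with $\Lambda=\ZZ/\ell^n$, where $\ell$ is any prime.

\subsection{Shimura varieties of Hodge type}
Assume that $(\sG,\sX)$ is of Hodge type and that $\delta<d$. Fix a Siegel embedding and an integer $N_0\ge3$ prime to $p$. Let $\overline{\mathscr A}$ be a smooth projective toroidal compactification over $\ZZ_p$ of the Siegel variety of level $N_0$, with relative strict normal crossings boundary \cite{FC}.

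For $N$ prime to $p$, let $K^p(N)$ be the intersection of $\sG(\AAA_f^p)$ with the principal congruence subgroup of level $NN_0$. These groups are cofinal among tame levels. Put $X_m=\Sh_{K^p(1)G_m}$. We use the period map $\pi_\HT$ of \cite{Sch15,CS17}, pulled back to toroidal compactifications as in \cite{PS}.

\begin{lemma}\label{lemma-Z}
For large $m_0$, the variety $X=X_{m_0}$ has a smooth projective toroidal compactification $\overline X$, with strict normal crossings boundary, which maps to $\overline{\mathscr A}$. It contains a smooth closed subvariety $\overline Z$, transversal to the boundary strata, with the following properties.
\begin{enumerate}
\item With $Z=\overline Z\cap X$, restriction $H^i(X,\mathcal V)\to H^i(Z,\mathcal V)$ is injective for $i<d-\delta$ and every local system $\mathcal V$.
\item The preimage of $\overline Z$ in $\overline X_\infty$ does not meet $\pi_\HT^{-1}(\Fl^Y)$.
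\end{enumerate}
\end{lemma}
\begin{proof}
Embed $\Fl$ in the Siegel flag variety, and the latter in projective space by its Pl\"ucker coordinates. The Zariski closure of $\Fl^Y$ over $\cO_C$ has special fiber of dimension $\delta$. So there are homogeneous polynomials $s_0,\dots,s_\delta$ over $\cO_C$, of the same degree $k$, with $\max_j|s_j|=1$ on $\Fl^Y$.

We recall a construction from \cite[Lemma 2.1.1 and the proof of Theorem 4.3.1]{Sch15}. At sufficiently deep level at $p$, the minimal compactification $\mathscr A^*$ of the Siegel variety has a formal model on which the Hodge line bundle extends to an ample line bundle $\omega$. At infinite level, $\omega$ is the pullback of the integral line bundle $\cO(1)$. Modulo $p$, the Pl\"ucker coordinates descend to sections of $\omega/p$.

Choose $a$ such that $\omega^{ak}$ is very ample and has no $H^1$. Then the $s_j^a$ modulo $p$ lift to sections $\sigma_j$ of $\omega^{ak}$. Any such lifts satisfy $\max_j|\sigma_j|=1$ on $\pi_\HT^{-1}(\Fl^Y)$.

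For large $m_0$, we have a quasi-finite map $X\to\mathscr A^*$. Choose $\overline X$ using a sufficiently fine cone decomposition, and let $\overline Z$ be the common zero locus of the $\sigma_j$. Then (2) holds.

The possible tuples of lifts form a $p$-adically open set, so we can choose a tuple which is generic for the Zariski topology. Bertini's theorem gives smoothness and transversality. The Lefschetz theorem for quasi-finite maps from smooth varieties \cite[Part II, \S1.2]{GM} says that the pair $(X,Z)$ is $(d-\delta-1)$-connected on each component. This gives (1).
\end{proof}

Let $\overline X(N)\to\overline X$ be the Kummer \'etale cover pulled back from the Siegel variety of level $NN_0$.

\begin{lemma}\label{lemma-Sen}
Assumption \ref{assump} holds. At each geometric point $x$ of $\overline X_\infty$ above a chart, the matrices $\theta_i(x)$ span $\fn_{\pi_\HT(x)}$.
\end{lemma}
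\begin{proof}
The Tate module $\mathbb L$ of the universal abelian variety has unipotent monodromy along the boundary. Under the logarithmic $p$-adic Simpson correspondence \cite[\S3]{DLLZ2}, it corresponds to the graded Hodge bundle with its Kodaira--Spencer field $\sum\Theta_i\,d\log T_i$. Choose charts on which this bundle is free. Then $\mathbb L\otimes\widehat\cO$ has a basis over $\widetilde U_0$ on which $\Gamma$ acts through the exponentials of the $\Theta_i$. Comparing it with the tautological basis over $\overline X_\infty$ gives $P$, after possibly changing the sign of the $\Theta_i$.

The last assertion of the lemma is the computation of the geometric Sen operator in \cite[\S4.2]{RC}. It states that the Sen operator maps the logarithmic tangent bundle isomorphically onto the pullback of the bundle $(\fn_x)$ along $\pi_\HT$.

For Assumption \ref{assump}(2), choose each chart so that it maps into the generic fiber of an affine formal open of $\overline{\mathscr A}$ on which the boundary components have equations $S_j$. After shrinking the charts, each $S_j$ is a unit times a monomial in the $T_i$. The cover of level $NN_0$ is finite \'etale over the interior of $\overline{\mathscr A}$, and its ramification indices along the boundary divide $N$ \cite[Chapter IV]{FC}. We conclude by Abhyankar's lemma.
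\end{proof}

\begin{prop}\label{prop-Hodge}
Theorem \ref{thm-types} holds for the tame levels $K^p(N)$.
\end{prop}
\begin{proof}
The variety $\Sh_{K^p(N)G_m}$ is a union of components of $X_{m,N}$. By Lemma \ref{lemma-Z}(1), it suffices to show that for $i<d$ the restriction map
\begin{equation}\label{eq-restriction}
H^i(X_{m,N},\cL_m/\ell^n)\to H^i(Z_{m,N},\cL_m/\ell^n)
\end{equation}
is killed by a power of $p$ which is independent of $\ell$, $n$ and $N$.

\emph{A neighborhood of $\overline Z$.} By Lemmas \ref{lemma-Z}(2) and \ref{lemma-Sen}, the functions $Y(\theta_j)$ have no common zero above $\overline Z$. By quasi-compactness, there is an integer $k$ such that $\max_j|Y(\theta_j)|\ge p^{-k}$ above $\overline Z$, on every chart.

On the affinoid perfectoid $\widetilde U_0\times_{\overline X}\overline X_\infty$, choose functions $u_j$ of finite level with $\|u_j-Y(\theta_j)\|\le p^{-k-1}$. For large $m_1$, the loci $|u_j|\ge p^{-k}$ at finite level are good affinoids over $\overline X_{m_1}$. The union $V\subseteq\overline X_{m_1}$ of their images is a quasi-compact open which contains the preimage of $\overline Z$.

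Any quasi-compact space which is Kummer \'etale over a good affinoid is covered by finitely many good affinoids. So $V$ has a Kummer \'etale hypercover whose terms are finite disjoint unions of good affinoids. We take $m$ so large that the results of \S\ref{section-local} apply to the finitely many of them which occur in simplicial degrees at most $d$.

\emph{The case $\ell\neq p$.} By the comparison of algebraic and analytic \'etale cohomology \cite[\S3.8]{Huber}, the map \eqref{eq-restriction} factors through the cohomology of the complement of the boundary in $V_{m,N}$. This cohomology vanishes in degrees less than $d$, by Proposition \ref{prop-local-l} and the spectral sequence of the hypercover.

\emph{The case $\ell=p$.} Take $r=2d+1$. By Proposition \ref{prop-local-p} and the same spectral sequence, there is an integer $c$ such that
$$p^c\eta^{2d}\varepsilon_m\cdot\big(H^i(V_{2m,N},\AAA_{r,n})\otimes R_m\big)=0$$
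for all $i<d$, $N$ and $n$.

Let $\overline S$ be $\overline X_{2m,N}$ or $\overline Z_{2m,N}$, and let $S$ be its interior. The space $\overline S$ is proper and log smooth. By purity and the primitive comparison theorem \cite[\S4.6 and Theorem 6.2.1]{DLLZ1}, the natural map
$$H^i(S,\ZZ/p^n)\otimes_{\ZZ_p}A_r\to H^i(\overline S,\AAA_{r,n})$$
is an almost isomorphism. The cited theorem is the case $r=n=1$, and the general case follows by d\'evissage. In particular, the kernel is killed by $p^r$.

Let $\alpha\in H^i(X_{2m,N},R_m/p^n)$. The map $\overline Z_{2m,N}\to\overline X_{2m,N}$ factors through $V_{2m,N}$. Therefore
$$(p^{c+r}\varepsilon_m\alpha)|_{Z_{2m,N}}\otimes\eta^{2d}=0\quad\text{in }H^i(Z_{2m,N},R_m/p^n)\otimes_{\ZZ_p}A_r.$$
The quotient $A_r/\ZZ_p\eta^{2d}$ is an extension of $A_{2d}$ by $\cO_C/\ZZ_p$, so it is $p$-torsion free. It follows that $(p^{c+r}\varepsilon_m\alpha)|_{Z_{2m,N}}=0$.

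Finally, on the cohomology of $\cL_m/p^n$, consider the composite of pullback to level $2m$, the operator $\varepsilon_m$, and the trace. It is multiplication by $|G_m/G_{2m}|^2$, and each of the three maps commutes with restriction to $Z$. So $p^{c+r}|G_m/G_{2m}|^2$ kills \eqref{eq-restriction}.
\end{proof}

\subsection{Passing to abelian type}
\begin{proof}[Proof of Theorem \ref{thm-types}]
Choose a datum $(\sG',\sX')$ of Hodge type and a central isogeny $\sG'_\der\to\sG_\der$ which identifies the adjoint data. The pair $(L_\der,Y)$ extends to admissible pairs for $\sG'$ and $\sG_\ad$, with the same $\delta$. Write $G'_m$ and $G_{\ad,m}$ for their congruence subgroups. For large $m$, all the characters $\psi_m$ are pulled back from $G_{\ad,m}$.

Fix a component $\sX^+$ of the common symmetric domain, and put
$$\Gamma'(N)=\sG'(\QQ)_+\cap K'^p(N)G'_m.$$
The arithmetic subgroups of $\sG'/\sG'_\der$ are finite, because $\sG'$ is of Hodge type. By neatness, $\Gamma'(N)\subseteq\sG'_\der(\QQ)$, and $\Gamma'(N)$ embeds in $\sG_\ad(\QQ)$. Let $M=R_m(\psi_m)/\ell^n$. By Proposition \ref{prop-Hodge}, there is an integer $c'$ such that $p^{c'}$ kills $H^j(\Gamma'(N),M)$ for all $j<d-\delta$, $N$, $\ell$ and $n$.

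A component of $\Sh_{K^pG_m}$ has the form $\Delta\backslash\sX^+$. Here $\Delta$ is the image in $\sG_\ad(\QQ)$ of $\sG(\QQ)_+\cap gK^pG_mg^{-1}$, for some $g\in\sG(\AAA_f)$. Adjoint groups satisfy weak approximation. So we can conjugate by an element of $\sG_\ad(\QQ)^+\cap g_pG_{\ad,m}$. After this, $\Delta\subseteq G_{\ad,m}$, and the local system is given by $\psi_m|_\Delta$.

The group $\Delta$ contains $\Gamma'(N)$ with finite index when $N$ is sufficiently divisible. Since $G_{\ad,m}$ normalizes $G'_m$, every $\Delta$-conjugate of $\Gamma'(N)$ contains some $\Gamma'(N')$. So the groups $\Gamma'(N)$ are cofinal with a system of normal subgroups $\Delta'\subseteq\Delta$. In the limit, the Hochschild--Serre spectral sequence reads
$$E_2^{a,b}=H^a_{\mathrm{cts}}\Big(\varprojlim\Delta/\Delta',\ \varinjlim_NH^b(\Gamma'(N),M)\Big)\Longrightarrow H^{a+b}(\Delta,M).$$
The terms with $b<d-\delta$ are killed by $p^{c'}$. Hence $p^{dc'}$ kills $H^i(\Delta,M)$ for $i<d-\delta$. This bound is independent of $K^p$ and of the component.
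\end{proof}

\subsection{Annihilation by Hecke operators}
Let $C_*$ be the singular chain complex of $\sX\times\sG(\AAA_f^p)/K^p$. To a smooth $R_m[G(\QQ_p)]$-module $\Pi$ we attach the complex
$$\operatorname{Hom}_{R_m[\sG(\QQ)]}(C_*\otimes\Pi,\ R_m\otimes\Lambda).$$
For $\Pi=R_m[G(\QQ_p)/K_p]$, it computes the cohomology of $\Sh_{K^pK_p}$ with its Hecke action. For $\Pi=\cInd_{G_m}^{G(\QQ_p)}R_m(\psi_m)$, it computes the cohomology of $\Sh_{K^pG_m}$ with coefficients in the local system attached to $(L,-Y)$.

Thus a Hecke operator which factors through this compact induction factors through the cohomology groups of Theorem \ref{thm-types}. The same holds for homology, and hence for compactly supported cohomology.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take the pair $(L,Y)$ attached in \S\ref{section-hecke} to an unramified principal character. Then $\delta=0$. Fix one $m$ which is large enough for Corollary \ref{cor-factor} and Theorem \ref{thm-types}. These two results give the theorem with $R_m\otimes\Lambda$ in place of $\Lambda$. Since $R_m$ is a nonzero free abelian group, the theorem follows.
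\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
By \eqref{eq-D}, we have $\xi(p^c\cD)\neq0$ in the situations of (1) and (3), and both statements follow. In (2), the groups $H^i(\Sh_{K^pK_p^{\mathrm{hs}}},\ZZ)$ with $i\ne d$ are killed by $p^c\cD$. The torsion subgroup in degree $d$ is a quotient of $H^{d-1}(\Sh_{K^pK_p^{\mathrm{hs}}},\QQ/\ZZ)$, so it is killed as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-any-level}]
Let $\lambda$ be a nonzero $\psi_N$-Whittaker functional on $\pi$, and let $(L,Y)$ be attached to $\psi_N$. By \eqref{eq-idempotent}, for each $v\in\pi$ we have $\lambda(e_mv)=\lambda(v)$ when $m$ is large. So we can fix an $m$ to which Theorem \ref{thm-types} applies and for which $e_m\pi\ne0$.

Since $\pi$ is irreducible, there are $g,g'\in G(\QQ_p)$ such that $e_{K_p}ge_mg'e_{K_p}$ is nonzero on $\pi^{K_p}$. A positive integer multiple of this operator has coefficients in $R_m$ and factors through $\cInd_{G_m}^{G(\QQ_p)}R_m(\psi_m)$. By Theorem \ref{thm-types}, a further multiple kills all the groups $H^i(\Sh_{K^pK_p},\Lambda)\otimes R_m$ with $i<d$.

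Expand this multiple in a $\ZZ$-basis of $R_m$. Each coefficient is an integral Hecke operator which kills all the groups $H^i(\Sh_{K^pK_p},\Lambda)$ with $i<d$. At least one of them is nonzero on $\pi^{K_p}$.
\end{proof}

\begin{thebibliography}{DLLZ23b}

\bibitem[AHTW26]{AHTW} L.~A'Campo, B.~Hevesi, J.~A. Thorne, and D.~Whitmore. Local-global compatibility of automorphic Galois representations over CM fields at $p$, 2026. arXiv:2607.11763.

\bibitem[Boy19]{Boyer} P.~Boyer. Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor. {\em J. Inst. Math. Jussieu}, 18:499--517, 2019.

\bibitem[CGH$^+$20]{CGH} A.~Caraiani, D.~Gulotta, C.-Y. Hsu, C.~Johansson, L.~Mocz, E.~Reinecke, and S.-C. Shih. Shimura varieties at level $\Gamma_1(p^\infty)$ and Galois representations. {\em Compositio Math.}, 156, 2020.

\bibitem[CHZ26]{CHZ} A.~Caraiani, L.~Hamann, and M.~Zhang. Intersection cohomology of Igusa stacks, 2026. arXiv:2607.25889.

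\bibitem[CS17]{CS17} A.~Caraiani and P.~Scholze. On the generic part of the cohomology of compact unitary Shimura varieties. {\em Ann. of Math.}, 186:649--766, 2017.

\bibitem[CS24]{CS24} A.~Caraiani and P.~Scholze. On the generic part of the cohomology of non-compact unitary Shimura varieties. {\em Ann. of Math.}, 199:483--590, 2024.

\bibitem[CSh80]{CaSh} W.~Casselman and J.~Shalika. The unramified principal series of $p$-adic groups II. The Whittaker function. {\em Compositio Math.}, 41:207--231, 1980.

\bibitem[DvHKZ24]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim, and M.~Zhang. Igusa stacks and the cohomology of Shimura varieties, 2024. arXiv:2408.01348.

\bibitem[DLLZ23a]{DLLZ1} H.~Diao, K.-W. Lan, R.~Liu, and X.~Zhu. Logarithmic adic spaces: some foundational results. In {\em $p$-adic Hodge theory, singular varieties, and non-abelian aspects}. Springer, 2023.

\bibitem[DLLZ23b]{DLLZ2} H.~Diao, K.-W. Lan, R.~Liu, and X.~Zhu. Logarithmic Riemann--Hilbert correspondences for rigid varieties. {\em J. Amer. Math. Soc.}, 36:483--562, 2023.

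\bibitem[FC90]{FC} G.~Faltings and C.-L. Chai. {\em Degeneration of abelian varieties}. Springer, 1990.

\bibitem[GM88]{GM} M.~Goresky and R.~MacPherson. {\em Stratified Morse theory}. Springer, 1988.

\bibitem[HL23]{HL} L.~Hamann and S.~Y. Lee. Torsion vanishing for some Shimura varieties, 2023. arXiv:2309.08705.

\bibitem[Hub96]{Huber} R.~Huber. {\em \'Etale cohomology of rigid analytic varieties and adic spaces}. Vieweg, 1996.

\bibitem[Kos21]{Kos} T.~Koshikawa. On the generic part of the cohomology of local and global Shimura varieties, 2021. arXiv:2106.10602.

\bibitem[LM15]{LM} E.~Lapid and Z.~Mao. A conjecture on Whittaker--Fourier coefficients of cusp forms. {\em J. Number Theory}, 146:448--505, 2015.

\bibitem[LS12]{LS} K.-W. Lan and J.~Suh. Vanishing theorems for torsion automorphic sheaves on compact PEL-type Shimura varieties. {\em Duke Math. J.}, 161:1113--1170, 2012.

\bibitem[MW87]{MW} C.~M\oe glin and J.-L. Waldspurger. Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques. {\em Math. Z.}, 196:427--452, 1987.

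\bibitem[Pan22]{Pan} L.~Pan. On locally analytic vectors of the completed cohomology of modular curves. {\em Forum Math. Pi}, 10:e7, 2022.

\bibitem[PS16]{PS} V.~Pilloni and B.~Stroh. Cohomologie coh\'erente et repr\'esentations galoisiennes. {\em Ann. Math. Qu\'ebec}, 40:167--202, 2016.

\bibitem[RC22]{RC} J.~E. Rodr\'iguez Camargo. Locally analytic completed cohomology, 2022. arXiv:2209.01057.

\bibitem[Rod75]{Rod} F.~Rodier. Mod\`ele de Whittaker et caract\`eres de repr\'esentations. In {\em Non-commutative harmonic analysis}, Lecture Notes in Math. 466, pages 151--171. Springer, 1975.

\bibitem[Sch13a]{Sch13} P.~Scholze. $p$-adic Hodge theory for rigid-analytic varieties. {\em Forum Math. Pi}, 1:e1, 2013.

\bibitem[Sch13b]{Survey} P.~Scholze. Perfectoid spaces: a survey. In {\em Current developments in mathematics 2012}. International Press, 2013.

\bibitem[Sch15]{Sch15} P.~Scholze. On torsion in the cohomology of locally symmetric varieties. {\em Ann. of Math.}, 182:945--1066, 2015.

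\bibitem[YZ25]{YZ} X.~Yang and X.~Zhu. On the generic part of the cohomology of Shimura varieties of abelian type, 2025. arXiv:2505.04329.

\end{thebibliography}
\end{document}
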